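\documentclass[12pt]{article}
\usepackage{theorem}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
{\theorembodyfont{\rm}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
}

\newcommand{\ra}{\rightarrow}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
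\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\oV}{\overline{V}}
\newcommand{\oE}{\overline{E}}
\newcommand{\oM}{\overline{M}}
\newcommand{\ocM}{\overline{\mathcal M}}
\newcommand{\pf}{\noindent{\em proof:} }

\title{Log canonical models of the moduli space of curves
for $\alpha>3/8$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

This paper gives a modular interpretation, in every genus and for all
$\alpha>3/8$, of the birational models
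$$\oM_g(\alpha)=\Proj \oplus_{n}
\Gamma(\ocM_g,n(K_{\ocM_g}+\alpha\delta)).$$

Hassett \cite{Ha} found these spaces for $g=2$. They are $\oM_2$ for
$\alpha>9/11$, the invariant-theory quotient of binary sextics for
$7/10<\alpha\le 9/11$, and a point for $\alpha=7/10$. The general
expectation was formulated by Alper, Fedorchuk, and Smyth \cite{AFS2}
as the {\em modularity principle}: $\oM_g(\alpha)$ should be the good
moduli space \cite{Al} of an open substack of the stack of Gorenstein
curves with ample dualizing sheaf.

The program has since been completed in genus three by Hyeon and Lee
\cite{HL}, and in genus four by Ascher, DeVleming, Liu, and Wang
\cite{ADLW}. In genus five, Fedorchuk and Smyth \cite{FS} found the
last nontrivial model. In arbitrary genus, the literature establishes
the principle for $\alpha>2/3-\epsilon$ \cite{HH1,HH2,AFSW,AFS3}.
Recent intrinsic approaches are due to Tasin and Viviani \cite{TV}, who
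recover Deligne-Mumford stability from $\Theta$-stability when
$\alpha>9/11$, and to Gori, Modin, and Pernice \cite{GMP}, who
construct proper moduli spaces of curves with $A_r$ singularities for
$r\le 5$.

Theorem~\ref{thm:main} proves {\em the modularity principle for every
$g\ge 2$ and every $\alpha>3/8$ such that $K_{\ocM_g}+\alpha\delta$ is
big}. The stacks are smooth. They parametrize curves with planar
singularities, which need not be reduced. For $g\le 5$ the divisor is
not big when $\alpha\le 3/8$, so one argument covers all the birational
models in genera two through five. We characterize the limits of a
one-parameter family by a minimum property. We do not list the critical
values of $\alpha$, and we prove nothing for $\alpha\le 3/8$.

We work with one value of $\alpha$ at a time, without crossing walls.
To a curve over a valued field and a lattice $V$ of differentials we
attach a model $\cC(V)$ and a number $F(V)$. When $V$ minimizes $F$, an
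analysis of quadrics shows that $\cC(V)$ is Gorenstein, with
unobstructed special fiber. On the other hand, $F$ comes from a nef
divisor on a compactified frame bundle. This yields both the log
canonical sections and the affine charts of the good moduli space.

\

The ground field $k$ is algebraically closed of characteristic zero.
Curves and subcurves are projective Cohen-Macaulay schemes of pure
dimension one. A scheme is {\em planar} if its tangent spaces have
dimension at most two. Elements of $V$ are linear forms on $\bP(V)$.

Let $\lambda_j$ be the determinant of the bundle of $j$-differentials,
and put $\lambda=\lambda_1$. The relations
$K_{\ocM_g}=13\lambda-2\delta$ and
$\lambda_j=\lambda+\binom j2(12\lambda-\delta)$ \cite{HaMu,Mu} give
$$K_{\ocM_g}+\alpha\delta=(2-\alpha)L,\qquad
L=\lambda_2-\beta\lambda,\qquad \beta=\frac{13(1-\alpha)}{2-\alpha}.$$
Thus $\alpha>3/8$ means $\beta<5$. Until \S\ref{subsect:main} we fix a
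rational number $\beta$ with
\begin{equation}\label{eq:range}
1<\beta<\min(5,\,6-6/g).
\end{equation}

\section{Geometry over a valuation ring}
\subsection{Elementary facts about models}

Let $R=k[[\pi]]$, with fraction field $\bK$, and let $C$ be a smooth
geometrically connected curve of genus $g$ over $\bK$. A {\em model} of
$C$ is a flat projective $R$-scheme with generic fiber $C$. It is
{\em semistable} if its special fiber is reduced and nodal. Dualizing
sheaves are relative to $R$.

We extract roots of $\pi$ whenever convenient, and identify models and
lattices with their base changes. Lengths and valuations are rescaled so
that base change preserves them. Lattices in a $\bK$-vector space have a
degree, defined up to a constant by
$\deg V-\deg V'=\mathrm{length}(V/V')$ for $V'\subset V$.

See \cite{BPR,Te} for the following facts. The Berkovich curve $C^{an}$
contains the metrized dual graph of each semistable model, and the
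complement of this graph is a union of open discs. Let $\Sigma$ be the
graph of the stable model. Differentials have a canonical norm
$\|\cdot\|_y$ at $y\in C^{an}$. Local generators of the dualizing sheaf
of a semistable model have norm one on its graph. On a disc with
coordinate $u$, the norm of $du$ is the radius.

An invertible sheaf $\cN$ on a model, extending $\omega_C$, has a
{\em potential}
$$\phi_{\cN}(y)=\log\|\eta\|_y,$$
where $\eta$ generates $\cN$ at the specialization of $y$. We have
$\cN\subset\cN'$ on a common normal model exactly when
$\phi_{\cN}\le\phi_{\cN'}$. On a semistable model $\cY$ with components
$Y_y$ we have $\cN=\omega_{\cY}(\sum\phi_{\cN}(y)Y_y)$. The potential is
then linear with integral slopes on the edges, and decreases with slope
one away from the graph. Moreover
\begin{equation}\label{eq:degree}
\deg\cN|_{Y_y}=2g_y-2+\sum_e(1+s_e),
\end{equation}
where $g_y$ is the geometric genus and the $s_e$ are the outgoing slopes
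on the half-edges at $y$.

\subsection{The model attached to a lattice}

Let $V\subset H^0(\omega_C)$ be a lattice, and put
$$b(y)=\max_{\eta\in V}\log\|\eta\|_y,\qquad b^+=\max(b,0),\qquad
\Sigma_V=\Sigma\cup\{b\ge 0\}.$$
Choose a semistable model on which $V$ generates an invertible sheaf and
$b$ does not change sign inside an edge. This sheaf is nef, with
potential $b$. On an edge leading away from $\Sigma$, the slope of $b$
is therefore $-1-d$, where $d\ge0$ is the degree on the tree of
components beyond the edge. Contract that tree if $d=0$ or if $b<0$ on
it. Then subdivide every remaining edge. Call the resulting model $\cY$
and its special fiber $Y$, and set
$$\cA=\sum b^+(y)Y_y,\qquad \cL=\cL(V)=\omega_{\cY}(\cA).$$
The divisor $\cA$ is Cartier, $V\subset H^0(\cL)$ generates $\cL$ along
$\cA$, and
\begin{equation}\label{eq:potential}
\phi_{\cL}=b^+-\mathrm{dist}(\,\cdot\,,\Sigma_V).
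\end{equation}

A rational leaf of $Y$ not contained in $\cA$ has $b=0$ and outgoing
slope at least two. So by (\ref{eq:degree}), $\cL$ is nef, and it has
positive degree on each component that meets $\cA$ without being
contained in it. A connected curve of degree zero either lies in $\cA$,
where an element of $V$ trivializes $\cL$, or is a chain of rational
curves disjoint from $\cA$. Hence $\cL$ descends to an ample invertible
sheaf on the contraction of these curves.

\begin{defn}
For $j\ge1$, define lattices in $H^0(\omega_C^j)$ by
$$E_j=H^0(\cY,\omega_{\cY}\otimes\cL^{j-1}),\qquad S_j=V^j+E_j,$$
where $V^j$ is the image of $\Sym^jV$. With $S_0=R$, put
$$\cC(V)=\Proj\oplus_j S_j,\qquad F(V)=\deg S_2-\beta\deg V.$$
The lattice $V$ is {\em minimal} if it minimizes $F$ among the lattices
over all finite extensions of $\bK$.
\end{defn}

Any semistable model carrying $\cL$ gives the same $E_j$. The sum
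$\oplus E_j$ is an ideal in $\oplus H^0(\cL^j)$, with quotient finite
over $\Sym V$. Thus $\oplus S_j$ is finitely generated, and
$\cC=\cC(V)$ is a model with a morphism $\rho:\cY\ra\cC$. The sheaf
$\cO_{\cC}(1)$ is invertible and pulls back to $\cL$.

The sheaf $\cJ=\rho_*\cO_{\cY}(-\cA)$ is an ideal both in $\cO_{\cC}$
and in its normalization $\rho_*\cO_{\cY}$. It defines a subscheme
$\cD\subset\cC$, which is the scheme-theoretic image of $\cA$ in
$\bP(V)$. Write $C_0$ and $D$ for the special fibers of $\cC$ and $\cD$.
Away from $D$, the fiber $C_0$ is nodal. We have $H^0(\cJ(j))=E_j$ and
\begin{equation}\label{eq:H1}
H^1(\cJ(j))\subset H^1(\omega_{\cY}\otimes\cL^{j-1})=
\begin{cases}R& j=1,\\ 0& j\ge2.\end{cases}
\end{equation}
Since $Y$ is reduced, at each generic point $\zeta$ of $C_0$ we have
\begin{equation}\label{eq:socle}
\fm_{\zeta}\cJ_{\zeta}\subset\pi\cJ_{\zeta}.
\end{equation}

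\begin{lem}\label{lem:compare}
Let $\cN$ be an invertible extension of $\omega_C$ to a model $\cZ$.
Suppose $\phi_{\cN}\ge0$ at the points specializing to generic points of
the special fiber. If $V\subset H^0(\cN)$, then $\cL(V)\subset\cN$.
\end{lem}
\pf Choose a semistable model $\cY'\ra\cZ$ in which no rational tail is
contracted. Then $\omega_{\cY'}$ is nef over $\cZ$, and the negativity
lemma gives $\omega_{\cY'}\subset\cN$. So $\phi_{\cN}$ is nonnegative on
the graph of $\cY'$, which contains $\Sigma$, and has slope $-1$ away
from it. Also $\phi_{\cN}\ge b$. Now compare with
(\ref{eq:potential}). $\square$

\

Consequently $\cL(V)$ increases with $V$, and it does not change when
$V$ is enlarged inside $H^0(\cL(V))$. By the trace map, the lemma also
applies to the dualizing sheaf of any Gorenstein model $\cZ$, and gives
\begin{equation}\label{eq:contain}
S_j(V)\subset H^0(\omega_{\cZ}^j)\quad\text{for } V=H^0(\omega_{\cZ}).
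\end{equation}

\begin{rem}[Bibliographic note]
Gorenstein contractions governed by piecewise linear functions and
limits of differentials appear in \cite{BB,CC}. For the principle that
semistable limits minimize a degree, see \cite{WX}.
Proposition~\ref{prop:basic} is an analog of the tests by linear
subspaces in the work of Gieseker and Mumford \cite{Mu}.
\end{rem}

\section{Projective geometry}\label{sect:proj}

Throughout this section $V$ is minimal. We choose $R$ so that $V$ and
$\cY$ are defined over it, and give $\pi$ valuation one. The goal is to
show that $\cO_{\cC}(1)=\omega_{\cC}$ and to control the singularities
of $C_0$.

\subsection{The basic inequality}

Put $\oV=V\otimes k$ and $T=S_2\otimes k$, and let $\oE\subset T$ be the
image of $E_2$. Let $I\subsetneq\oV$ be a subspace, with zero locus
$\Lambda\subset\bP(\oV)$. Consider the elements of $E_2$ that vanish, as
sections of $\omega_{\cY}\otimes\cL$, on every component of $\supp\cA$
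mapped into $\Lambda$. Let $\oE_I\subset\oE$ be their image. Set
$$T_1=I\oV+\oE,\qquad T_2=I^2+\oE_I,$$
$$r=\dim\oV/I,\qquad q=\dim T/T_1,\qquad m=\dim T_1/T_2.$$

\begin{prop}\label{prop:basic}
We have $2q+m\le\beta r<5r$.
\end{prop}
\pf Let $t=\pi^{1/2}$, and let $V'$ be generated by $tV$ and the
preimage of $I$ in $V$. It has colength $r/2$. On a component of
$\supp\cA$ mapped into $\Lambda$, we have $b\ge1$ and $b$ drops by
$1/2$. So elements of $E_2(V')\subset E_2$ vanish on that component
modulo $t$. Hence, modulo $\pi$, the lattice $S_2(V')$ lies in the
submodule generated by $T_2$ and $tT_1$. Its colength in $S_2$ is at
least $(2q+m)/2$, and $F(V')\ge F(V)$ gives the result. $\square$

\

Let $Q\subset\bP(\oV)$ be the scheme cut out by the kernel of the
surjection $\Sym^2\oV\ra T/\oE$. It contains $D$. Write $I_x$ for the
linear forms vanishing at a point $x$.

\begin{lem}\label{lem:hull}
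\begin{enumerate}
\item The scheme $Q$ is planar.
\item Suppose $\supp\cA\ne Y$, and that $Q\cap\Lambda$ is a connected
open subscheme of $Q$ containing a one-dimensional component of $D$.
Then $m>0$, and $Q\cap\Lambda$ is not a smooth surface.
\end{enumerate}
\end{lem}
\pf For $x\in Q$ and $I=I_x$ we have $q=1$, so $m\le2$. The cotangent
space of $Q$ at $x$ is a quotient of $T_1/(I_x^2+\oE)$. This proves the
first assertion.

For the second, choose a connected component of $\supp\cA$ of positive
degree mapping into $Q\cap\Lambda$. It meets some component
$Y_0\not\subset\cA$ at a node $p$. Because we subdivided, the other
component through $p$ is contracted to $x=\rho(p)$. The sheaf $\cL$ is
nef and has positive degree on each connected component of the
normalization of $Y$ at $p$. So some element of $E_2$ generates
$\omega_{\cY}\otimes\cL$ at $p$.

Let $u$ be a coordinate on $Y_0$ at $p$, with $\cA|_{Y_0}=\{u^s=0\}$.
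Restricting sections of $\cL^2$ gives
$$\sigma:T\ra k[u]/(u^{s+1}),\qquad \sigma(\oE)=(u^s),\qquad
\sigma(\oE_I)=\sigma(\oE_{I_x})=0.$$
The scheme $\{u^s=0\}$ maps into $Q\cap\Lambda$, so $\sigma(I^2)=0$.
Thus $m>0$.

If $Q\cap\Lambda$ is a smooth surface, extend this map to
$\{u^{s+1}=0\}\ra Q$. We obtain $\sigma':T/\oE\ra k[u]/(u^{s+1})$, which
agrees with $\sigma$ on $I_x^2$. Then $\sigma-\sigma'$ kills
$I_x^2+\oE_{I_x}$ but not $\oE$. This gives $m\ge3$ for the subspace
$I_x$, a contradiction. $\square$

\subsection{Hyperplane sections and quadrics}

Call a one-dimensional subscheme of $\bP(\oV)$ {\em dependent} if its
general hyperplane section fails to impose independent conditions on
quadrics. The next lemma is a form of Max Noether's bound valid for
nonreduced curves. Its proof uses the classical device of
differentiating with respect to the hyperplane.

\begin{lem}\label{lem:circuit}
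A planar dependent scheme $Z$ contains a subcurve $Z^*$ on which linear
forms have rank $r\ge3$ and quadrics have rank at least $3r-3$.

Suppose the latter rank equals $3r-3$. Let $i\in H^0(\cO_Z(1))$ be such
that $i\oV\subset\oV^2$ on the general hyperplane section. Then $i$
agrees on $Z^*$ with a linear form.
\end{lem}
\pf Let $h$ be the generic linear form, and $k'$ the algebraic closure
of its field of definition. Choose a minimal subscheme
$\Gamma\subset Z_{k'}\cap\{h=0\}$ that fails to impose independent
conditions on quadrics, and let $d$ be its length. Dehomogenize by a
general element of $\oV$. Let $W\ni1$ be the span of $\oV$ in
$\cO_{\Gamma}$, of dimension $w\ge2$.

By minimality, $W^2$ is the kernel of a functional $\theta$ and contains
no nonzero ideal. So the form $\theta(ab)$ is nondegenerate, $W$ is
isotropic, and $d\ge2w$. If $aW\subset W$, then $\theta(a\,\cdot)$ kills
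$W^2$, so $a\in k'$.

As $Z$ is planar, its local rings at generic points have the form
$k(\zeta)[y]/(y^n)$. At each of its points, $\Gamma$ is therefore cut
out by $h$ on a subcurve of $Z$ defined over $k$. Let $Z^*$ be the union
of these subcurves. Let $O$ be the product of their local rings over
$k'$ at the respective points, so that $O/h=\cO_{\Gamma}$. For
$l\in\oV$, the derivation $\partial_l$ of $k'/k$ with $\partial_lh=l$
acts on $O$.

Let $U\supset\oV$ be a $k$-space of sections of $\cO_Z(1)$ whose span on
$\Gamma$ is still $W$. Let $U_j\subset U\otimes k'$ consist of the
elements divisible by $h^j$ in $O$.

If $v=ah\in U_1$, then $\partial_lv$ restricts to $al$ on $\Gamma$.
Hence $aW\subset W$ and $a|_{\Gamma}\in k'$. Thus $U_1=U_2\oplus k'h$.

If $v=ah^2\in U_2$, then $\partial_lv=(2al+h\partial_la)h\in U_1$. So
$al|_{\Gamma}\in k'$ for all $l$, which forces $a|_{\Gamma}=0$ and
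$\partial_lv\in U_2$. Therefore $U_2$ is defined over $k$, and its
elements vanish on $Z^*$. So $U$ has rank $w+1$ on $Z^*$.

Taking $U=\oV$ gives $r=w+1$. The quadrics $h\oV$ have rank $r$ on $Z^*$
and vanish on $\Gamma$. So quadrics have rank at least
$r+d-1\ge3r-3$. In case of equality, $d=2w$ and $W=W^{\perp}$. Then
$iW\subset W^2$ implies $i|_{\Gamma}\in W$, and we may take
$U=\oV+ki$. $\square$

\subsection{Saturation}

Define subschemes $D=D_0\supset D_1\supset\cdots$ by
$\cO_{D_n}\simeq\pi^n\cO_{\cD}/\pi^{n+1}\cO_{\cD}$. Let $n_0$ be the
least $n$ for which $D_n$ is not dependent. Put
$\cK=\pi^{n_0}\cO_{\cC}+\cJ$, and let $\cK^+\subset\rho_*\cO_{\cY}$ be
its $S_2$-hull.

\begin{lem}\label{lem:saturate}
We have $H^0(\cK^+(1))\subset V$, and $H^0(\cK^+(j))\subset S_j$ for
$j\ge2$.
\end{lem}
\pf The sheaf $\cG=\cK^+/\cJ$ agrees with $\pi^{n_0}\cO_{\cD}$ outside a
finite set. A general $\eta\in V$ is a nonzerodivisor on $\cG$. For
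$j\ge2$, the module $\pi^{n_0}V^j$ surjects onto $(\cG/\eta\cG)(j)$, by
Nakayama's lemma and the choice of $n_0$. By (\ref{eq:H1}), sections of
$\cG(j)$ lift to $\cK^+(j)$ for $j\ge1$. Therefore
\begin{equation}\label{eq:generate}
H^0(\cK^+(j))=\eta H^0(\cK^+(j-1))+\pi^{n_0}V^j+E_j,\qquad j\ge2.
\end{equation}
Let $V'=V+H^0(\cK^+(1))$. Then $\cL(V')=\cL$, and
$S_2(V')\subset S_2+\eta V'$ by (\ref{eq:generate}). So
$$F(V')-F(V)\le(1-\beta)\,\mathrm{length}(V'/V),$$
and $V'=V$. The rest follows from (\ref{eq:generate}) by induction.
$\square$

\begin{prop}\label{prop:independent}
The scheme $D$ is not dependent.
\end{prop}
\pf Suppose $n_0\ge1$. Apply Lemma~\ref{lem:circuit} to $D_{n_0-1}$, and
let $\Lambda$ be the span of $Z^*$. Then $3r-3\le q\le\binom{r+1}2$, so
Proposition~\ref{prop:basic} gives
$$3\le r\le5,\qquad q=3r-3,\qquad m\le5-r.$$
In particular $T/T_1$ injects into $H^0(\cO_{Z^*}(2))$.

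If $r\le4$, then $Q\cap\Lambda$ is a plane or a quadric surface. As $Q$
is planar, this surface is smooth and open in $Q$. If $r=5$, then
$Q\cap\Lambda$ is an intersection of three quadrics in $\bP^4$, hence
connected. It is again open in $Q$, since $m=0$ makes its ideal
idempotent. In all cases Lemma~\ref{lem:hull} forces $\supp\cA=Y$. Hence
$D$ is connected, $D\subset\Lambda$, and $\oE_I=0$. We shall show that
$I^2=0$ in $T$ as well.

{\em Step 1.} Let $M=T_1/(I^2+\oE)$, a quotient of $I\otimes(\oV/I)$. We
claim that
\begin{equation}\label{eq:M}
M=I_x\cdot I\ \text{ for all } x\in Q\cap\Lambda,\qquad
M=h\cdot I\ \text{ for general } h\in\oV.
\end{equation}
We may assume $r\le4$. Take $i\in I$ and $l\notin I_x$. As
$Q\subset\Lambda$ near $x$, one of the quadrics defining $Q$ is
congruent to $il$ modulo $I_x^2$. Its restriction to $\Lambda$ is
singular at $x$, hence zero. So $il\in I_xI+\oE$, which is the first
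claim.

The second claim is clear if $\dim M\le1$. Otherwise $\dim M=2$ and
$r=3$. If each $h\in\oV/I$ had $hI$ in the kernel of a nonzero
functional on $M$, a dimension count would give one functional working
for a pencil of $h$. This contradicts the first claim.

{\em Step 2.} We find a splitting $V=V_0\oplus\tilde I$, with $\tilde I$
lifting $I$, such that $\tilde I$ maps into $\pi^{n_0}\cO_{\cD}(1)$. Any
lift maps into $\pi\cO_{\cD}(1)$. Suppose $\tilde I$ maps into
$\pi^n\cO_{\cD}(1)$ with $1\le n<n_0$. Division by $\pi^n$ gives
$$\varphi:I\ra H^0(\cO_{D_n}(1)).$$

Choose $z_1,\dots,z_q\in V_0^2$ lifting a basis of $T/T_1$. Together
with $\tilde IV$, they generate $S_2/E_2$. A relation $\sum i_av_a=0$ in
$M$ therefore lifts to a congruence
$$\sum i_av_a\equiv\sum c_bz_b \pmod{\tilde I^2+\pi\tilde IV+E_2},
\qquad c_b\in R.$$
The $z_b$ are independent on each of $D_0,\dots,D_n$, because these
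contain $Z^*$. So $\pi^n$ divides every $c_b$, and
$\sum\varphi(i_a)v_a$ is the restriction of a quadric to $D_n$.

By (\ref{eq:M}), it follows that
$\varphi(I)\oV\subset\oV^2+h\varphi(I)$ for general $h$. By
Lemma~\ref{lem:circuit}, each $\varphi(i)$ agrees on $Z^*$ with a linear
form. Altering $\tilde I$ by elements of $\pi^nV_0$, we may assume that
$\varphi(I)$ vanishes on $Z^*$.

The quadric attached to a relation now vanishes on $Z^*$. It is thus
zero in $T/T_1$, and vanishes on $D_n$. So $iv\mapsto\varphi(i)v$ is
well defined on $M$. By the first part of (\ref{eq:M}), the sheaf
generated by $\varphi(I)$ has zero fiber at every point. Hence
$\varphi=0$, completing the induction.

{\em Step 3.} We now have $\tilde I\subset H^0(\cK(1))$. Since $n_0\ge1$
and $\cA\ge Y$, we have $\cK^2\subset\pi\cK$. Lemma~\ref{lem:saturate}
gives $\tilde I^2\subset\pi S_2$. Thus $T_2=0$ and
$m=3g-3-q=3(g-r)$. As $m\le2$, we get $r=g$. Proposition~\ref{prop:basic}
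then reads $6g-6\le\beta g$, contrary to (\ref{eq:range}). $\square$

\

We record some consequences. Lemma~\ref{lem:saturate} with $n_0=0$ says
that $\cC$ is Cohen-Macaulay, that $V=H^0(\cO_{\cC}(1))$, and that
$S_j=H^0(\cO_{\cC}(j))$. For $j\ge1$, multiplication by a general
$\eta\in V$ is injective on $H^1(\cO_{\cD}(j))$, so this group vanishes.
By (\ref{eq:H1}),
\begin{equation}\label{eq:cohomology}
H^1(\cO_{\cC}(1))=H^1(\cJ(1))\subset R,\qquad
H^1(\cO_{\cC}(j))=0\quad(j\ge2).
\end{equation}
Hence $\oV=H^0(\cO_{C_0}(1))$ and $T=H^0(\cO_{C_0}(2))$. Finally, $\oV$
surjects onto $H^0(\cO_D(1))$, since $H^1(\cJ(1))$ is torsion-free and
$H^1(\pi\cO_{\cD}(1))=0$.

\subsection{The Gorenstein property}

For a subcurve $Z\subset C_0$, let $r(Z)$ and $q(Z)$ be the ranks of
$\oV$ and $T$ on $Z$. Restriction to a general hyperplane gives
\begin{equation}\label{eq:rank}
q(Z)\ge r(Z)+\deg Z\qquad\text{for } Z\subset D.
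\end{equation}
For a reduced subcurve $B\subset D$, let $B'\subset C_0$ be the subcurve
defined by $\cI_B^2$ at the generic points of $B$. Put $\epsilon(B)=1$
if $B=(C_0)_{\red}$, and $\epsilon(B)=0$ otherwise.

\begin{lem}\label{lem:tests}
\begin{enumerate}
\item We have $q(B)+q(B')\le\beta r(B)$ and
$q(B')\ge r(B')+\deg B'-\epsilon(B)$.
\item If $0\ne y\in\oV$ is nilpotent on $C_0$, then
$\beta\le\dim y\oV+1$. If $y^2=0$, then $\beta\le\dim y\oV$.
\end{enumerate}
\end{lem}
\pf Let $\Lambda$ be the span of $B$. Then $T_1$ vanishes on $B$. The
sections defining $\oE_I$ lie in $\pi\cJ$ at the generic points of $B$,
so $T_2$ vanishes on $B'$. Proposition~\ref{prop:basic} gives the first
inequality.

For the second, take $\eta\in\oV$ general. It suffices to show that $T$
has corank at most $\epsilon(B)$ on $B'\cap\{\eta=0\}$. Modulo $\cJ$ it
is surjective, by Proposition~\ref{prop:independent}. Let $P\subset Y$
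be the divisor of $\eta$ on the components dominating components of $B$.
The cokernel of $E_2\ra(\omega_Y\otimes\cL)|_P$ is dual to
$H^0(Y,\cL^{-1}(P))$. The sheaf $\cL(-P)$ is nef, and has positive
degree if $\epsilon(B)=0$. So this cokernel has dimension at most
$\epsilon(B)$.

A nilpotent $y$ lifts to an element of $V\cap\pi H^0(\cL)$. The lattice
$V'=V+\pi^{-1/2}y$ therefore has the same $\cL$, and
$S_2(V')=S_2+\pi^{-1/2}yV+\pi^{-1}y^2$. The last assertions follow from
$F(V')\ge F(V)$. $\square$

\begin{lem}\label{lem:double}
Let $B$ be an integral curve of degree $e$ along which $D$ is
nonreduced. Then $B$ is a rational normal curve. Its conormal bundle $N$
in $D$ has $N(1)$ of degree $\nu\in\{0,1\}$, generated by the linear
forms vanishing on $B$.
\end{lem}
\pf Let $\Lambda$ be the span of $B$, so that $e\ge r-1$. Let
$2B\subset D$ be the double structure. If $2B\subset\Lambda$, then
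$3r-2\le q\le\binom{r+1}2$ by (\ref{eq:rank}). This forces $r\ge4$ and
$2q\ge5r$, which is impossible.

So some element of $I$ is nonzero on $2B$. Since $T_2$ vanishes on $2B$,
its multiples give $m\ge r$. As $q\ge r+e$,
Proposition~\ref{prop:basic} yields
$$e=r-1,\qquad q=2r-1,\qquad m\le r+1.$$
Thus $B$ is a rational normal curve, and $Q\cap\Lambda=B$ as schemes.
Hence $I$ generates $N(1)$, which is invertible because $D$ is planar.
If $\nu\ge2$, the base point free pencil trick gives
$m\ge2r-h^0(\cO_{\bP^1}(e-\nu))\ge r+2$. $\square$

\begin{prop}\label{prop:gorenstein}
We have $\omega_{\cC}=\cO_{\cC}(1)$.
\end{prop}
\pf By (\ref{eq:cohomology}) and duality, the identity of $\omega_C$
extends to an inclusion $\cO_{\cC}(1)\subset\omega_{\cC}$. Dualizing
$\cJ\subset\cO_{\cC}$ gives $\omega_{\cC}\subset\rho_*\cL$. The quotient
$\cF=\omega_{\cC}/\cO_{\cC}(1)$ is thus killed by $\cJ$. It has no
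nonzero subsheaves of finite length.

Suppose $\cC$ is Gorenstein at a generic point $\zeta$ of $C_0$, and
write $\cO(1)=z\omega_{\cC}$ there. The conductor $\mathfrak c$
satisfies $\mathfrak c\,\omega_{\cC}=\rho_*\omega_{\cY}=\cJ(1)$. Hence
$\cJ\subset\mathfrak c=z\cJ$, and $z$ is a unit. So at each generic
point of $\supp\cF$, the local ring of $C_0$ has embedding dimension at
least two.

For a connected reduced subcurve $B\subset\supp\cF$ of degree $e$, we
therefore have $\deg B'\ge3e$. Since $2\le r(B)\le e+1$,
Lemma~\ref{lem:tests} and (\ref{eq:rank}) give
\begin{equation}\label{eq:small}
r(B')+(\deg B'-3e)\le(\beta-5)r(B)+4+\epsilon(B)\le2\beta-6+\epsilon(B).
\end{equation}

We first exclude components $B$ of $\supp\cF$ that are as in
Lemma~\ref{lem:double} with $\nu=1$. For these $r(B')\ge e+3$, so
(\ref{eq:small}) forces $e=1$, $\deg B'=3$, and $B=(C_0)_{\red}$. Let
$d\ge2$ be the multiplicity of $D$ along $B$. By (\ref{eq:socle}), the
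maximal ideal at the generic point of $C_0$ has two generators, one of
them in the socle, and its $(d+1)$st power vanishes. So $2g-2\le d+2$.
But $N$ is trivial, so $g\ge h^0(\cO_D(1))\ge2d$. These inequalities are
incompatible.

When $\nu=0$, the bundles $N^j(1)$ have negative degree for $j\ge2$.
Consequently, for any $B\subset\supp\cF$, a linear form vanishing on
$B'$ vanishes on $D$ at the generic points of $B$.

Now assume $\cF\ne0$. Dualizing its defining sequence gives
$\mathcal Ext^1(\cF,\omega_{\cC})=\cF(-1)$. So
$\chi(\cF(-1))=-\chi(\cF)$, whence $\chi(\cF)>0$. Choose a nonzero
section of $\cF$ that is killed by $\pi$ and has connected support $B$.
By (\ref{eq:cohomology}) it lifts to $x\in H^0(\omega_{\cC})$. The class
$y\in\oV$ of $\pi x$ is nonzero and nilpotent. Its annihilator defines a
subcurve of $D$ supported on $B$, so $\dim y\oV\le r(B')$. If
$\epsilon(B)=0$, then $\dim y\oV+1\le2\beta-5<\beta$, contradicting
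Lemma~\ref{lem:tests}.

If $\epsilon(B)=1$, then
$$r(B')\le2\beta-5<7-12/g\le g.$$
So some nonzero $y\in\oV$ vanishes on $B'$. It lies in the image of
$\cJ$ at all generic points, so by (\ref{eq:socle}) it is killed by the
nilradical of $\cO_{C_0}$. Then $y^2=0$ and
$\dim y\oV\le r(B)\le2\beta-5<\beta$, again a contradiction. $\square$

\subsection{Singularities of the special fiber}

\begin{prop}\label{prop:planar}
The curve $C_0$ is planar.
\end{prop}
\pf Suppose its tangent space at $x$ has dimension at least three.
After a base change of degree two, $\cC$ has embedding dimension at
least four at $x$. We compute lengths over the new base. Let $\fm$ be
the ideal of $x$, and let $\sigma:\cZ\ra\cC$ be a resolution dominating
the blow-up of $\fm$. Define ideals $\cJ_i$ by
$$\cJ_i\,\omega_{\cC}=\sigma_*(\fm^i\omega_{\cZ}),$$
so that $\cJ_0=\cJ$.

Let $\fq$ be generated by two general elements of $\fm$. The Koszul
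complex and relative vanishing give $\cJ_{i+1}=\fq\cJ_i$ near $x$ for
$i\ge1$, as in Skoda's theorem (\cite{La} \S 9.6). Hence
$\fm\cJ_1\subset\fq$. The Gorenstein Artin ring $\cO_{\cC,x}/\fq$ has
embedding dimension at least two, so its socle lies in the square of its
maximal ideal. Thus $\cJ_1\subset\fq+\fm^2$. Varying $\fq$ gives
$\cJ_1\subset\fm^2$, and then $\cJ_i\subset\fm^{i+1}$ for all $i\ge1$.

Let $\cN=\fm\,\omega_{\cC}$, an invertible sheaf on the blow-up. Taking
$i$ large, we see that $\omega_{\cZ}\subset\cN$ along every component of
the special fiber of $\cZ$ that is finite over the blow-up. So
Lemma~\ref{lem:compare} applies to $V'=H^0(\fm\omega_{\cC})$. It gives
$E_2(V')\subset H^0(\cJ_1(2))$, and hence
$S_2(V')\subset H^0(\fm^2(2))$.

Next, $\cN$ is nef. It suffices to check this over each integral
component $Z\ni x$ of $C_0$. If $Z$ is smooth at $x$ or lies in $D$,
then $\deg Z\ge\mathrm{mult}_xZ$, as required. Otherwise $C_0$ is
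reduced along $Z$, and it is enough to find a nonzero element of
$H^0(\omega_Z)\subset\oV$ vanishing at $x$. If another component passes
through $x$, any nonzero element will do, and $p_a(Z)\ge1$. If not, then
$p_a(Z)\ge2$.

By Kawamata-Viehweg vanishing $H^1(\cJ_1(2))=0$, so $E_2$ surjects onto
$(\cJ/\cJ_1)(2)$. Also $V^2$ surjects onto $\cO_{\cD}/\fm^2$. Hence
$S_2$ surjects onto $\cO_{\cC}/\fm^2$, which has length at least five.
Thus $F(V')\le F(V)-5+\beta<F(V)$, a contradiction. $\square$

\

Subcurves of $C_0$ are now locally divisors on a smooth surface. If
$C_0$ is nonreduced along a smooth component $B$, put
$B^2=-\deg\cI_B/\cI_B^2$. Intersection numbers of distinct components
are defined by lengths. For $Z+B\le C_0$, the ideal of $Z$ in $Z+B$ is
then an invertible sheaf on $B$ of degree $-Z\cdot B$.

\begin{prop}\label{prop:multiple}
Each component $B$ along which $C_0$ is nonreduced is smooth and
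rational, with $B^2\ge0$.
\end{prop}
\pf If $D$ is nonreduced along $B$, this follows from
Lemma~\ref{lem:double}, as $B^2=e-\nu$. Otherwise $B$ has multiplicity
two, by (\ref{eq:socle}), and $B'=2B$. If $C_0\ne2B$,
Lemma~\ref{lem:tests} gives $2r(B)+3e<5r(B)$. If $C_0=2B$, then
$q(B')=3g-3=3e$, and we get $r(B)+4e<5r(B)$. Either way $e<r(B)$, so $B$
is a rational normal curve.

Let $B=\sum B_i$ be the union of the multiple components with
$B_i^2<0$. Suppose it is nonempty, of degree $e$. All multiple
components of $Z=C_0-2B$ have nonnegative self-intersection. Filtering
$\cO_Z$ therefore shows that $H^0(\cO_Z(-1))=0$. By duality,
$H^1(\cI_{2B}(2))=H^1(\omega_Z(1))=0$. Hence
$$q(2B)\ge\chi(\cO_{2B}(2))=4e+2\chi(\cO_B)-B^2.$$
Since $B\subset D$, we have $H^1(\cO_B(1))=0$, so
$r(B)\le e+\chi(\cO_B)$. Lemma~\ref{lem:tests} and (\ref{eq:rank}) now
give
$$e<B^2+2\chi(\cO_B)=\sum(B_i^2+2)\le e,$$
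which is absurd. $\square$

\section{Stack geometry}
\subsection{A smooth stack of planar curves}

Consider the stack of planar curves with $h^0(\cO)=1$ and $h^1(\cO)=g$,
such that $\omega^4$ is very ample and $H^1(\omega^j)=0$ for $j\ge2$. It
has finite type and is open in the stack of all curves.

\begin{defn}
Let $\cU$ be its largest smooth open substack in which the complement of
$\ocM_g$ has codimension at least two.
\end{defn}
The classes $\lambda_j$ are defined on $\cU$. The relations among them
extend from $\ocM_g$ to $\cU$, as do all sections $f$ of multiples of
$L$. Write $\cU_f$ for the locus where $f\ne0$.

\begin{prop}\label{prop:inU}
If $V$ is minimal, then $\cC(V)$ is a family of curves in $\cU$, with
$H^0(\omega_{\cC})=V$ and $H^0(\omega_{\cC}^j)=S_j$.
\end{prop}
\pf The statements about cohomology follow from (\ref{eq:cohomology})
and Proposition~\ref{prop:gorenstein}. By
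Proposition~\ref{prop:multiple}, each subcurve $Z$ has
$Z\cdot(C_0-Z)\ge0$, so $2p_a(Z)-2\le\deg Z$. Thus $\omega^4$ has degree
at least $2p_a(Z)+1$ on every subcurve, which implies that it is very
ample (\cite{CFHR} Theorem 1.1).

Let $\cT$ be the sheaf of first-order local deformations of $C_0$. As
$C_0$ is a local complete intersection, its obstructions lie in
$H^1(\cT)$, and its first-order deformations surject onto $H^0(\cT)$.
Modulo a subsheaf of finite length, $\cT$ is invertible on
$C_0-(C_0)_{\red}$. Let $B$ be a multiple component, of degree $e$.
Adjunction gives $(C_0-B)\cdot B=e+2$. Restricting the cotangent complex
to $B$ and taking determinants gives
$$\deg\cT|_B=e-\deg\Omega_{C_0}|_B=e+2+B^2=C_0\cdot B.$$

So $\cT$ has a filtration whose one-dimensional quotients are invertible
sheaves on such curves $B$, of degree $Z\cdot B$ with
$Z\ge(C_0)_{\red}+B$. This degree is positive: every component meets $B$
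nonnegatively, and not all of these numbers vanish. Since
$B\simeq\bP^1$, every subsheaf of $\cT$ of colength at most two has
$H^1=0$.

Hence the versal deformation of $C_0$ is smooth. Its tangent space
surjects onto $\cT|_{\xi}$ for each subscheme $\xi$ of length two in the
singular scheme, and this property is open. Consider a component of the
locus of nonreduced fibers. Near its general point we can choose,
\'etale locally, two disjoint sections of the singular scheme. Its
tangent space maps to zero in the fibers of $\cT$ at both, so it has
codimension at least two. Among reduced planar curves, it is standard
that those which are not nodal have codimension at least two. $\square$

\subsection{A parameter space for lattices}

Choose a finite surjection $X\ra\ocM_g$ from a normal projective
variety, and a smooth dense open subset $X^{\circ}$ parametrizing smooth
curves. Let $W^{\circ}\ra X^{\circ}$ be the frame bundle of the Hodge
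bundle, a torsor under $G=\GL_g$. A $\bK$-point of $W^{\circ}$
determines a curve $C$ and a lattice $V$. Let $\cV$ denote the trivial
bundle of rank $g$ with the standard action of $G$.

\begin{prop}\label{prop:nef}
There is an equivariant completion $\cW$ of $W^{\circ}$, a smooth
Deligne-Mumford stack with projective coarse space $W$, with the
following property. For $j=2,4$, the bundle of $j$-differentials extends
to a nef equivariant vector bundle $\cS_j$ on $\cW$, whose pull-back
along the extension of any $\bK$-point of $W^{\circ}$ is $S_j(V)$.
\end{prop}
\pf The relative dualizing sheaf $\omega$ of the stable curve over $X$
is nef (\cite{Ke} Theorem 0.4). Let $\cP_j$ be the bundle of
differential operators $\omega\ra\omega^{j+1}$ of order at most $j$ in
the vector fields $\omega^{-1}$. It is an iterated extension of
$\cO,\omega,\dots,\omega^j$, hence nef. With $n=(2g-1)!$, consider the
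nef bundle
$$\cP=\omega^n\oplus\bigoplus_{j=0}^{2g-2}
\Sym^{n/(j+1)}(\cP_j\otimes\cV).$$
A frame on a smooth fiber $C$ gives a surjection $\cP|_C\ra\omega_C^n$.

We claim that over $R$ its image generates $\cL(V)^n$. It is enough to
check this at each point of $C(\overline{\bK})$. The point lies in a
disc of $C^{an}-\Sigma$. Let $u$ be a coordinate centered at the point
that identifies the disc with $\{|u|<1\}$. Then $du$ generates $\omega$,
and our operators are spanned by powers of $d/du$. (At a node $xy=a$,
take $x=x_0(1+u)$.) The image is generated at $u=0$ by $(c\,du)^n$,
where
$$|c|=\max\{1,\ |f^{(i)}(0)|^{1/(i+1)}:\ f\,du\in V,\ i\le2g-2\}.$$
At radius $\tau<1$ we have $\exp b=\max|f^{(i)}(0)|\tau^{i+1}$. Only
$i\le2g-2$ is needed here, since $f$ has at most $2g-2$ zeros. So the
path from our point enters $\Sigma_V$ at radius $1/|c|$. By
(\ref{eq:potential}), $c\,du$ generates $\cL(V)$ at the point, proving
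the claim.

Each frame thus gives a stable map $C\ra\bP(\cP)$. Take the closure of
$W^{\circ}$ in the product of the stack of stable maps with an
equivariant projective completion of $W^{\circ}$. Resolve equivariantly,
so that the boundary has simple normal crossings, and pass to the stack
of $n$th roots of its components.

On the universal curve $p:\cY\ra\cW$, the pull-back of $\cO(1)$ is
$\omega_p^n$ twisted by a Cartier divisor over the boundary. At a node,
this divisor has equation $x^s\prod t_i^{c_i}$, where the $t_i$ define
the boundary. The $c_i$ are divisible by $n$ because we took roots. So
is $s$, which is a slope of $n\phi_{\cL(V)}$. We may therefore divide
the divisor by $n$. This gives a nef invertible sheaf $\cL$ on $\cY$
inducing every $\cL(V)$.

The sheaf $\cE_j=p_*(\omega_p\otimes\cL^{j-1})$ is locally free and
commutes with base change. It is nef, by Viehweg's fiber product
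argument, which runs as follows. Pull back to a smooth projective
alteration $W'$ with normal crossing boundary, and let $H$ be very ample
on $W'$. The fiber powers of $\cY$ are toroidal and Gorenstein, so have
canonical singularities. On each, the product of $H$ with the copies of
$\cL^{j-1}$ is nef and big. By Kawamata-Viehweg vanishing and
Castelnuovo-Mumford regularity,
$\cE_j^{\otimes s}\otimes\omega_{W'}\otimes H^{\dim W'+1}$ is globally
generated for all $s$.

Over $W^{\circ}$, the bundle of $j$-differentials is a quotient of the
nef bundle $\Sym^j\cV\oplus\cE_j$. After a further equivariant
modification, this quotient extends to a quotient bundle $\cS_j$.
$\square$

\section{Birational geometry}
\subsection{Minimal lattices and log canonical sections}

Call $C/\bK$ {\em generic} if $\Spec\bK\ra M_g$ is dominant. Let $f$ be
a nonzero rational section of $nL$. Write $\ord_Vf$ for the valuation of
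$f(C)$ relative to the lattice
$(\det S_2)^n\otimes(\det V)^{-n\beta}$. Then
\begin{equation}\label{eq:ord}
\ord_{V'}f-\ord_Vf=n(F(V')-F(V)).
\end{equation}
This is the order of $f$ as a section of the nef linearized
$\bQ$-bundle
$$\mathbf F=\det\cS_2-\beta\det\cV$$
on $W$.

\begin{prop}\label{prop:sections}
Let $C$ be generic. Minimal lattices exist. We have $\ord_Vf\ge0$ for
every lattice $V$ and every $f\in\Gamma(\ocM_g,nL)$. If $V$ is minimal,
equality holds for some $f$ with $n>0$.
\end{prop}
\pf First consider a general curve over $k$. Normalize degrees to vanish
on the constant lattices. The Hilbert-Mumford index for $\mathbf F$ of a
nontrivial one-parameter subgroup of $G$ is $F(V)$, where $V$ is the
corresponding nonconstant lattice.

The second Hilbert point of a general canonical curve is semistable
\cite{AFS1}. This means that
$$\deg V^2\ge(6-6/g)\deg V;$$
for $g\le3$ it is an identity. So $F(V)>0$ if $\deg V>0$. Moreover $E_2$
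contains the constant lattice. Hence $\deg S_2\ge0$, with equality only
if $V$ lies in the constant lattice. So $F(V)>0$ also if $\deg V\le0$.

Fix an ample linearized bundle $\mathbf H$ on $W$. On the cocharacters
of a maximal torus, the indices of all points of $W$ form finitely many
continuous rational piecewise linear functions, for $\mathbf F$ and for
$\mathbf H$. Our point is therefore stable for the ample class
$\mathbf F+\epsilon\mathbf H$, for all small rational $\epsilon>0$.

Shrinking $X^{\circ}$, trivialize $\mathbf H$ equivariantly over
$W^{\circ}$. Choose a rational frame of the Hodge bundle that is regular
at the generic points of the divisors of $X-X^{\circ}$, and pull back
along it. We find a fixed effective divisor $A$ on $X$ such that
invariant sections of $n(\mathbf F+\epsilon\mathbf H)$ are sections of
$n(L+\epsilon A)$. Enlarging $A$, we may take it to be Cartier. So $L$
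is pseudoeffective throughout the range (\ref{eq:range}). It is then
big, because $\lambda_2-\lambda$ is ample \cite{CH}. Fix a nonzero
section $f_0$ of a multiple of $L$ on $X$ that vanishes along $A$.

Now let $C$ be generic, and lift it to $X$. Only finitely many
semistable loci occur for ample linearizations \cite{DH}. So one of them
is the semistable locus of $\mathbf F+\epsilon\mathbf H$ for a sequence
$\epsilon\ra0$. By semistable reduction in invariant theory (\cite{Mu}
Lemma 5.3), some frame on $C$ specializes into this locus. Let $V$ be
its lattice.

For each $\epsilon$ in the sequence, choose an invariant section $f$ of
some $n(\mathbf F+\epsilon\mathbf H)$ that is nonzero at the limit. Then
$$\ord_{V'}f+n\epsilon h(V')\ge0\quad\text{for all } V',$$
with equality for $V'=V$. Here $h(V')$ is the order of our
trivialization of $\mathbf H$. Letting $\epsilon\ra0$ in (\ref{eq:ord})
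shows that $V$ is minimal.

By Proposition~\ref{prop:inU}, $\ord_V$ of a regular section is its
order of vanishing along a morphism $\Spec R\ra\cU$. It is therefore
nonnegative, and (\ref{eq:ord}) extends this to every lattice.

Finally, the products $ff_0^{n\epsilon}$ are regular sections of
multiples of $L$ on $X$. Their orders at $V$, divided by their degrees,
tend to zero. They are integral over $\oplus\Gamma(\ocM_g,nL)$. This is
the log canonical ring of a klt pair, so it is finitely generated
\cite{BCHM}. Hence some generator has order zero at $V$, and so at every
minimal lattice. $\square$

\subsection{Generalities on affine varieties}

A {\em generic arc} in a variety is a dominant morphism from $\Spec R$.
Every closed point is the center of one, since $\bK$ has infinite
transcendence degree over $k$.

\begin{lem}\label{lem:affine}
Let $U$ be a smooth quasi-affine variety with torsion canonical class.
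Let $\sigma:Z\dashrightarrow U$ be dominant and generically finite, with
$Z$ projective, and let $\Delta$ be a nef effective Cartier divisor on
$Z$. Suppose that a generic arc in $Z$ has center outside $\Delta$ if
and only if its image extends to an arc in $U$. Then $U$ is affine.
\end{lem}
\pf Passing to a finite \'etale cover, we may assume that $\omega_U$ is
trivial. Replace $Z$ by a smooth alteration mapping to a completion of
$U$. The hypothesis then says that $\sigma^{-1}(U)=Z-\Delta$.

Regular functions on $U$ generate its function field and have poles only
along $\Delta$, so $\Delta$ is big. Kawamata-Viehweg vanishing gives
$$H^i(Z-\Delta,\omega_Z)=\varinjlim H^i(Z,\omega_Z(n\Delta))=0,
\qquad i>0.$$
The higher direct images of $\omega_Z$ vanish, and $\omega_U$ is a
direct summand of $\sigma_*\omega_Z|_U$. Hence $H^i(U,\cO_U)=0$ for
$i>0$.

Cover $U$ by finitely many affine sets $\{f_a\ne0\}$, with $f_a$ regular
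on $U$. The Koszul complex shows that the $f_a$ generate the unit ideal
of $\Gamma(U,\cO_U)$. So $U$ is affine. $\square$

\subsection{Application to $\ocM_g$}\label{subsect:main}

\begin{thm}\label{thm:main}
Let $g\ge2$, and let $\alpha\in(3/8,1]$ be a rational number such that
$K_{\ocM_g}+\alpha\delta$ is big. There is an open substack
$\ocM_g(\alpha)$ of the stack of Gorenstein curves of genus $g$ with
ample dualizing sheaf, having the following properties.
\begin{enumerate}
\item The log canonical model $\oM_g(\alpha)$ is its good moduli space.
\item It is smooth, irreducible, and of finite type. The curves that are
not nodal form a locus of codimension at least two.
\item Its curves are planar, and their multiple components are supported
on smooth rational curves.
\item In the range (\ref{eq:range}), it is the union of the $\cU_f$ for
$f\in\Gamma(\ocM_g,nL)$, $n>0$. The models of a generic curve $C/\bK$
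that lie in $\ocM_g(\alpha)$ are then exactly the $\cC(V)$ with $V$
minimal.
\end{enumerate}
\end{thm}
\pf Assume (\ref{eq:range}) first, and define $\ocM_g(\alpha)$ as in the
last assertion. Let $P\ra\cU$ be the bundle of frames of $H^0(\omega)$
and of $H^0(\omega^4)$. It is affine over a locally closed subscheme of
the Hilbert scheme of four-canonical curves. All the $\lambda_j$ are
torsion on $P$. These include the Pl\"ucker classes, so $P$ is
quasi-affine. Its canonical class is also torsion, since this can be
checked over $\ocM_g$.

Fix $0\ne f\in\Gamma(\ocM_g,nL)$, and let $P_f$ be the preimage of
$\cU_f$. We show that $P_f$ is affine. Let $W'\ra\cW$ be a projective
alteration. Let $Z\ra W'$ be the Grassmann bundle of quotients of rank
$7g-7$ of $\cS_4\oplus\cO^{7g-7}$. Its general point determines a frame
of $H^0(\omega^4)$, so there is a generically finite map
$Z\dashrightarrow P_f$. A generic arc in $Z$ gives a generic curve $C$,
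with lattices $V\subset H^0(\omega_C)$ and
$V_4\subset H^0(\omega_C^4)$. Consider three nef effective divisors.

The first is the divisor of $f$ as a section of $n\mathbf F$. It is
effective by Proposition~\ref{prop:sections}. An arc avoids it exactly
when $\ord_Vf=0$.

The second is the locus where $\cO^{7g-7}$ does not generate the
universal quotient. It is nef because $\cS_4$ is. An arc avoids it
exactly when $S_4(V)\subset V_4$.

For the third, note that $6L=\lambda_4+(5-6\beta)\lambda$. So the frames
turn a power of $f$ into a function $u$ on $P$. Blow up $Z$ so that $u$
becomes a morphism to $\bP^1$, and take the preimage of $\{0,\infty\}$.

Let $\Delta$ be the sum of these divisors. Suppose a generic arc avoids
$\Delta$. Then $\ord_Vf=0$, so $V$ is minimal and $\cC(V)$ lies in
$\cU_f$. As $u$ is a unit, $\deg V_4=\deg S_4(V)$. Hence
$V_4=S_4(V)=H^0(\omega^4_{\cC(V)})$, and the arc extends in $P_f$ with
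model $\cC(V)$.

Conversely, suppose the arc extends in $P_f$. Then $u$ is a unit. By
(\ref{eq:contain}) we have $S_4(V)\subset V_4$ and $\ord_Vf\le0$. So the
arc avoids $\Delta$. Lemma~\ref{lem:affine} now shows that $P_f$ is
affine.

Thus $\cU_f$ is the quotient of an affine variety by the reductive group
$\GL_g\times\GL_{7g-7}$. Its good moduli space is
$\Spec\Gamma(\cU_f,\cO)$. Multiples of $L$ have the same sections on
$\cU$ as on $\ocM_g$, so this is the chart $\{f\ne0\}$ of
$\oM_g(\alpha)$. These charts cover $\oM_g(\alpha)$, which proves the
first assertion.

The second assertion holds by the definition of $\cU$. We have also seen
that the model of every generic arc in $P_f$ is some $\cC(V)$ with $V$
minimal. With Proposition~\ref{prop:sections} this gives the fourth
assertion, and with Proposition~\ref{prop:multiple} it gives the third.

It remains to treat the values outside (\ref{eq:range}). If $\beta\le1$,
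the divisor is ample \cite{CH} and we take $\ocM_g$. For $g\ge6$ we have
$6-6/g\ge5$, so nothing is left. For $g=2,3,4$, the value $\beta=6-6/g$
corresponds to $\alpha=7/10,\,5/9,\,8/17$ respectively, and the divisor
is big only for larger $\alpha$ \cite{Ha,HL,Fe}. For $g=5$ it
corresponds to $\alpha=17/41$. Fedorchuk and Smyth \cite{FS} show that
$\oM_5(\alpha)$ is the invariant-theory quotient of nets of quadrics in
$\bP^4$ for all $\alpha\in(3/8,14/33]$. So for $\alpha\le17/41$ we may
use the stack attached to any value in $(17/41,14/33)$. $\square$

\begin{rem}
The bound $\beta<5$ is what makes $Q$ and $C_0$ planar, and all of
\S\ref{sect:proj} depends on this. The elliptic four-fold point is not
planar. It has weights $1$ and $5$ on $\lambda$ and $\lambda_2$, so the
heuristics of \cite{AFS2} place it at exactly $\alpha=3/8$. We therefore
expect, but do not prove, that planar curves no longer suffice at this
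value when $g$ is large.
\end{rem}

\end{document}
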